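\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\SL}{\operatorname{SL}(2,\CC)}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
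\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}

\title[Non-abelian cosmic strings and GIT]{Non-abelian cosmic strings, balanced vortices,\\ and Geometric Invariant Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the existence problem for the Einstein--Bogomol'nyi equations on the Riemann sphere, for an arbitrary gauge group and an arbitrary Hamiltonian K\"ahler target. The result holds more generally for gravitating vortices with non-negative topological constant. A solution exists precisely when the vortex can be placed on a round sphere with its energy centred at the origin. For holomorphic triples and quiver bundles of any rank, we identify this condition with GIT polystability for the action of $\SL$ on the moduli space. This proves a conjecture of Garc\'ia-Prada when the topological constant is non-negative. We also show that this hypothesis cannot be removed.
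\end{abstract}

\maketitle
\setlength{\parskip}{5pt}
\setlength{\parindent}{0pt}
\tableofcontents

\section{Introduction}

The gravitating vortex equations were introduced by \'Alvarez-C\'onsul, Garcia-Fernandez and Garc\'ia-Prada \cite{AGG2} as a dimensional reduction of the K\"ahler--Yang--Mills equations \cite{AGG1}, and extended to general gauge theories in \cite{AGG3}. Fix a compact connected Lie group $K$ with complexification $G$. Let $M$ be a K\"ahler manifold, not necessarily compact, with a holomorphic $G$-action such that $K$ acts by isometries with equivariant moment map $\mu$. Let $P$ be a holomorphic principal $G$-bundle over $\PP^1$ and $\phi$ a holomorphic section of $P\times_G M$. The equations, for a K\"ahler form $\omega$ of area $V$ on $\PP^1$ and a reduction $h$ of $P$ to $K$, are
\begin{equation}\label{eq:GV}
\begin{split}
iF_h+\mu_h\,\omega&=0,\\
\rho_\omega-\alpha\,\theta_h&=c\,\omega .
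\end{split}
\end{equation}
Here $\alpha>0$ is a coupling constant, $\rho_\omega$ is the Ricci form, $F_h$ is the curvature of the Chern connection, $\mu_h$ is the moment map evaluated on $\phi$, and
\[
\theta_h=|\partial_h\phi|^2\omega-\langle\mu_h,iF_h\rangle
\]
(see Section \ref{sec:vortices} for conventions). The number $m=\int\theta_h$ is topological, and $c=(4\pi-\alpha m)/V$. A solution $h$ of the first equation is called a \emph{vortex} for $\omega$. For a vortex, $\theta_h=(|\partial_h\phi|^2+|\mu_h|^2)\omega\geq0$ is the energy density. When $c=0$, the system \eqref{eq:GV} is the Einstein--Bogomol'nyi system of the gauged sigma model with potential $|\mu|^2$.

For $G=\CC^*$ and $M=\CC$ one recovers, after rescaling $\phi$ and $\alpha$, the equations of \cite{AGG2}. Their solutions with $c=0$ are the self-dual cosmic strings of \cite{CG}. It was observed in \cite{AGG2} that the hypothesis of Yang's existence theorem for these strings \cite{Y1,Y2} is the polystability of the divisor of $\phi$ in the sense of Geometric Invariant Theory (GIT). The authors suggested that the same methods might apply to cosmic strings in other field theories. In the abelian model, existence for polystable divisors, $c\geq0$ and all admissible areas was later proved in \cite{FPY}, and the converse in \cite{AGGPY}. For holomorphic triples of higher rank, Garc\'ia-Prada conjectured an analogous correspondence \cite[Conjecture 4.4]{GP}, and Pingali constructed symmetric non-abelian examples \cite{Pi}.

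We establish such a correspondence for every $G$ and $M$. A metric on $\PP^1$ is \emph{round} if it has constant curvature. It then identifies $\PP^1$ with the unit sphere through a map $\mathbf x\colon\PP^1\to\RR^3$, which is unique up to rotations.

\begin{definition}
The pair $(P,\phi)$ is \emph{balanced} for the area $V$ if there are a round metric of area $V$ and a vortex $h$ for it such that $\int\mathbf x\,\theta_h=0$.
\end{definition}

This condition does not involve $\alpha$. Once vortices exist, it asks for a critical point of a convex function on hyperbolic $3$-space.

\begin{theorem}\label{th:main}
Let $\alpha>0$ and $V>0$.
\begin{enumerate}
\item[\textup{(1)}] If \eqref{eq:GV} has a solution of area $V$, then $(P,\phi)$ is balanced for the area $V$. The solution is unique up to automorphisms of $(\PP^1,P,\phi)$.
\item[\textup{(2)}] If $c\geq0$ and $(P,\phi)$ is balanced for the area $V$, then \eqref{eq:GV} has a solution of area $V$.
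\end{enumerate}
\end{theorem}

To make the criterion algebraic, fix a finite quiver without oriented cycles and real numbers $\tau_i$ indexed by its vertices. A \emph{quiver bundle} $E$ consists of holomorphic vector bundles $E_i$ on $\PP^1$ and a homomorphism $\phi_a\colon E_i\to E_j$ for each arrow $a\colon i\to j$. It defines a pair $(P,\phi)$ with $G=\prod\operatorname{GL}(\rk E_i,\CC)$ and
\[
\mu_i=\sum_{a\colon j\to i}\phi_a\phi_a^*-\sum_{a\colon i\to j}\phi_a^*\phi_a-\tau_i,
\qquad
\theta_h=\ddb|\phi|^2+\sum_i\tau_i\tr iF_{h_i}.
\]
Holomorphic triples correspond to the quiver with one arrow. Put $t_i=\tau_iV/2\pi$, and assume that these numbers are rational. The $t$-polystable quiver bundles of fixed ranks and degrees form a projective moduli space $Y$. The group $\SL$ acts on $Y$ and on a natural ample determinant line bundle $\cL$, which we describe in Section \ref{sec:GIT}.

\begin{theorem}\label{th:GIT}
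A quiver bundle $E$ is balanced for the area $V$ if and only if it is $t$-polystable and its point in $Y$ is GIT polystable for the action of $\SL$ on $(Y,\cL)$. This condition is therefore necessary for the solvability of \eqref{eq:GV} for every $\alpha>0$, and it is sufficient when $c\geq0$. For $c\geq0$, the isomorphism classes of solutions are in bijection with the points of $Y/\!\!/\SL$.
\end{theorem}

For triples this is Garc\'ia-Prada's conjecture in the range $c\geq0$. We normalize the Higgs field and the coupling constant as dictated by the moment map, so our constants differ from those in \cite{GP}. The conjecture is stated there without a restriction on $c$, and in that form it is false: for every $c<0$, Proposition \ref{prop:sharp} gives GIT polystable triples with no solution.

By dimensional reduction \cite[Section 4]{GP}, Theorem \ref{th:GIT} also decides, in the same range of couplings, which of the $\operatorname{SU}(2)$-equivariant bundles on $\PP^1\times\PP^1$ defined by triples carry an invariant solution of the K\"ahler--Yang--Mills equations. In contrast with the abelian model, the answer depends on the area in a non-trivial way, and more than half of the zeros of the Higgs field may sit at one point (Example \ref{ex:wall}).

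The proof of Theorem \ref{th:main} uses the reduced $\alpha$-K-energy. Its convexity along geodesics was proved in the abelian case in \cite{AGGPY} (see also \cite{PY}). We follow that argument, and the scheme of Darvas and Rubinstein \cite{DR}, to obtain part (1). The new point is a second property of the same functional: for $c\geq0$ it is the entropy plus a \emph{concave} function of the area form. As a result, a lower bound on the three-dimensional family of round metrics implies a lower bound on all metrics. The estimate which makes this precise (Lemma \ref{lem:dyadic}) is related in spirit to Berman's thermodynamical formalism \cite{Be} and to Zhang's comparison of the algebraic and analytic $\delta$-invariants \cite{Zh}. Pairs with a circle of symmetries are treated with symplectic potentials, as in \cite{Do}. The geometric compactness theory of \cite{FPY} is not needed, so we also obtain a new proof of the existence theorems of \cite{Y1,Y2,FPY} on the sphere with prescribed area.

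\section{Vortices for a varying metric}\label{sec:vortices}

\subsection{Conventions}

We fix an invariant symmetric complex bilinear form $\langle\cdot,\cdot\rangle$ on $\mathfrak g$, positive definite on $i\mathfrak k$. Hermitian products are written $(\cdot,\cdot)$ and are linear in the first argument. The infinitesimal action of $\xi\in\mathfrak g$ at $x\in M$ is $\xi x\in T^{1,0}_xM$. The moment map $\mu\colon M\to i\mathfrak k$ is normalized by
\[
\langle d\mu(\bar w),\xi\rangle=(\xi x,w),\qquad w\in T_x^{1,0}M .
\]
For example, $\mu(x)=xx^*-\tau$ on $\CC^r$. The norm of a $(1,0)$-form $\beta$ is given by $i\beta\wedge\bar\beta=|\beta|^2\omega$.

Rescaling $\omega$, $\alpha$ and the metric of $M$ by constants, we assume from now on that $V=1$. Thus
\[
c=4\pi-\alpha m,
\]
and a \emph{metric} will mean a smooth K\"ahler form of area one.

A reduction $h$ determines a Chern connection, Hermitian metrics on $\ad P$ and on the pull-back by $\phi$ of the vertical tangent bundle, and the Hermitian section $\mu_h$ of $\ad P$. Any other reduction is $he^s$ for a unique Hermitian section $s$ of $\ad P$, and $|s|$ is the pointwise distance in $G/K$.

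Two standard facts hold over any complex base (see \cite{CGS,Mu}). First, by the definition of the moment map,
\begin{equation}\label{eq:dmu}
\langle\dbar\mu_h,\xi\rangle=(\xi\phi,\partial_h\phi).
\end{equation}
Second, the form $i(\partial_h\phi\wedge\partial_h\phi)-\langle\mu_h,iF_h\rangle$ is closed, being the pull-back of the minimal coupling form.

Let $h_t$ be a path of reductions and $s=h^{-1}\dot h$. Regard the path as one reduction over the product of $\PP^1$ with a strip, where $t=\zeta+\bar\zeta$. The $\zeta$-component of $\partial_h\phi$ is then $s\phi$, and the $d\zeta\wedge d\bar z$-component of the coupling form is $i\partial_{\bar z}\langle\mu_h,s\rangle$. The two facts give the last two of the formulae
\begin{equation}\label{eq:var}
\dot F_h=\dbar\partial_hs,\qquad
\langle\dot\mu_h,\xi\rangle=(\xi\phi,s\phi),\qquad
\dot\theta_h=\ddb\langle\mu_h,s\rangle .
\end{equation}
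In particular, along $h_t=he^{ts}$,
\begin{equation}\label{eq:conv}
\frac d{dt}\langle iF_{h_t},s\rangle=|\dbar s|_{h_t}^2\,\omega-\tfrac12\ddb|s|^2,
\qquad
\frac d{dt}\langle\mu_{h_t},s\rangle=|s\phi|^2_{h_t}.
\end{equation}

Fix a reduction $h_0$. Let $\Psi(h)\in C^\infty(\PP^1)$ be the fibrewise Kempf--Ness function and $\cD_0(h)\in\RR$ the Donaldson functional \cite{Mu}. They vanish at $h_0$, and satisfy $\dot\Psi=\langle\mu_h,s\rangle$ and $\dot\cD_0=\int\langle iF_h,s\rangle$. Hence $\theta_h=\theta_{h_0}+\ddb\Psi(h)$. The vortices for $\omega$ are the critical points of
\[
\cD(h,\omega)=\cD_0(h)+\int\Psi(h)\,\omega .
\]
Note that this functional is affine in $\omega$.

Let $\fa$ be the space of holomorphic sections $\xi$ of $\ad P$ with $\xi\phi=0$, and let $\fa_h$ be the subspace of $h$-Hermitian ones. By \eqref{eq:conv}, $\cD(he^{ts},\omega)$ is convex in $t$, with second derivative $\|\dbar s\|^2+\|s\phi\|^2$. So a vortex $h$ minimizes $\cD(\cdot,\omega)$, and the other vortices for $\omega$ are the $he^s$ with $s\in\fa_h$. These are the pull-backs of $h$ by the automorphisms $e^{s/2}$ of $(P,\phi)$. It follows that $\theta_h$ is the same for all of them. We denote it by $\theta_\omega$.

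\subsection{Existence and estimates}

\begin{proposition}\label{prop:vortex}
Suppose that $h_0$ is a vortex for some metric $\omega_0$. Then every metric $\omega=\omega_0+\ddb\varphi$ admits a vortex $h_\omega$, which can locally be chosen to depend smoothly on $\omega$. After applying an automorphism of $(P,\phi)$, we have $h_\omega=h_0e^s$ with
\begin{equation}\label{eq:C0}
\sup|s|\leq C(1+\osc\varphi).
\end{equation}
With this choice, bounds for $\omega$ in $C^0$ and in $C^{k,\gamma}$ give bounds for $h_\omega$ in $C^{1,\gamma}$ and in $C^{k+2,\gamma}$, respectively, where $0<\gamma<1$.
\end{proposition}

\begin{proof}
We first prove the estimates for a given vortex $h$ for $\omega$. Minimize the $L^2(\omega_0)$-distance from $h$ to the finite-dimensional family of vortices for $\omega_0$, and apply an automorphism which takes the minimizer to $h_0$. Then $h=h_0e^s$ with $s$ orthogonal to $\fa_{h_0}$.

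Put $\sigma=(1+|s|^2)^{1/2}$, so that $|\dbar\sigma|\leq|\dbar s|_{h_t}$ along $h_t=h_0e^{ts}$. Integrating \eqref{eq:conv} in $t$ and using the two vortex equations,
\[
\sigma\,\ddb\sigma\geq\langle iF_{h_0}-iF_h,s\rangle
=\langle\mu_h,s\rangle\omega-\langle\mu_{h_0},s\rangle\omega_0
\geq\langle\mu_{h_0},s\rangle(\omega-\omega_0).
\]
Thus $\ddb(\sigma+C\varphi)\geq-2C\omega_0$ with $C=\sup|\mu_{h_0}|$, and Green's formula gives
\[
\ell:=\sup|s|\leq\int|s|\,\omega_0+C_1(1+\osc\varphi),\qquad C_1\geq1 .
\]
Either \eqref{eq:C0} holds with constant $2C_1$, or $\ell\geq1$ and $\hat s=s/\ell$ satisfies $\int|\hat s|\,\omega_0\geq\frac12$. Consider the second case. The metrics induced by $h_0e^{t\hat s}$, $0\leq t\leq1$, are uniformly equivalent. By convexity and the orthogonality of $\hat s$ to $\fa_{h_0}$,
\[
\cD(h,\omega_0)\geq\ell\,\cD(h_0e^{\hat s},\omega_0)
\geq\epsilon\ell\big(\|\dbar\hat s\|^2+\|\hat s\phi\|^2\big)
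\geq\epsilon'\ell\|\hat s\|^2\geq\epsilon'\ell/4 .
\]
On the other hand $\cD(h,\omega)\leq\cD(h_0,\omega)=0$, and $\theta_h,\theta_{h_0}$ are non-negative forms of mass $m$. Hence
\[
\cD(h,\omega_0)=\cD(h,\omega)-\int\varphi\,(\theta_h-\theta_{h_0})\leq m\osc\varphi .
\]
This proves \eqref{eq:C0}, and so $\mu_h$ is bounded in terms of $\osc\varphi$.

A Hermitian metric on a holomorphic vector bundle which is uniformly equivalent to a fixed one, and has bounded mean curvature, is bounded in $W^{2,p}$ for all $p<\infty$ (see \cite[Lemma 6.4]{Si} and \cite[Proposition 1]{BS}). Applying this in a faithful representation of $G$, and then Schauder estimates, gives the remaining bounds.

It remains to prove that the existence of a vortex is an open condition on $\omega$, with smooth dependence. Existence for all $\omega$ then follows by the continuity method. Put $R(h,\omega)=iF_h+\mu_h\omega$ and let $\xi\in\fa$. By \eqref{eq:var}, the number $\int\langle R(h,\omega),\xi\rangle$ is independent of $h$. By \eqref{eq:dmu}, the function $\langle\mu_h,\xi\rangle$ is holomorphic, hence constant, so this number is also independent of $\omega$. It therefore vanishes.

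Let $h_1$ be a vortex for $\omega_1$. The form $\Ad(e^{s/2})R(h_1e^s,\omega)$ is $h_1$-Hermitian. Its linearization in $s$ at $(0,\omega_1)$ is elliptic and self-adjoint, with kernel $\fa_{h_1}$. For $\omega$ near $\omega_1$, the Implicit Function Theorem gives $s\perp\fa_{h_1}$ and $\eta\in\fa_{h_1}$, depending smoothly on $\omega$, such that this form equals $\eta\,\omega_1$. Then
\[
0=\int\langle R(h_1e^s,\omega),\eta\rangle=\int\langle\Ad(e^{-s/2})\eta,\eta\rangle\,\omega_1 .
\]
Since $\Ad(e^{-s/2})$ is positive definite, $\eta=0$.
\end{proof}

\section{The reduced $\alpha$-K-energy}\label{sec:energy}

Both parts of Theorem \ref{th:main} assume that a vortex exists. By Proposition \ref{prop:vortex} we can take the reference metric to be any round one, say
\[
\omega_0=\tfrac1{2\pi}\ddb\log(1+|z|^2),\qquad\rho_{\omega_0}=4\pi\omega_0,
\]
and take $h_0$ to be a vortex for it. We write $\theta_0=\theta_{\omega_0}$. The system \eqref{eq:GV} is equivalent to the equation $\rho_\omega=c\omega+\alpha\theta_\omega$ for $\omega$ alone, and we call such a metric a \emph{solution}.

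Let $\varphi_\omega$ be the potential of $\omega$ with $\int\varphi_\omega\,\omega_0=0$. Let $d$ be the chordal distance, normalized so that $d(0,z)^2=|z|^2/(1+|z|^2)$. Then $\omega_0(B(p,r))=r^2$ for $r\leq1$, and
\begin{equation}\label{eq:green}
\varphi_\omega(p)=\frac1{2\pi}\int\log d(p,\cdot)^2\,(\omega-\omega_0).
\end{equation}
We write $\Ent(\omega|\omega')=\int\log(\omega/\omega')\,\omega$ and $\Ent(\omega)=\Ent(\omega|\omega_0)$. We will use the Gibbs inequality
\begin{equation}\label{eq:gibbs}
\int w\,\omega\leq\Ent(\omega|\omega')+\log\int e^w\omega'.
\end{equation}

\subsection{Convexity along geodesics}

For $\omega=\omega_0+\ddb\varphi$, put
\begin{align*}
J(\omega)&=\tfrac12\int i\partial\varphi\wedge\dbar\varphi,&
\cE(\varphi)&=\int\varphi\,\omega_0-J(\omega),\\
\cV(\omega)&=\min_h\cD(h,\omega),&
\cN(\varphi)&=\cV(\omega)+\int\varphi\,\theta_0 .
\end{align*}
Along a path of potentials, $\dot\cE=\int\dot\varphi\,\omega$. Also $\dot\cV=\int\Psi(h_\omega)\,\ddb\dot\varphi$, so that $\dot\cN=\int\dot\varphi\,\theta_\omega$. Define
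\[
\cK=\Ent-4\pi J,\qquad\cM=\cN-m\cE,\qquad\cK_\alpha=\cK+\alpha\cM .
\]
These depend only on $\omega$. The first is the Mabuchi K-energy, and
\begin{equation}\label{eq:first}
\dot\cM=\int\dot\varphi\,(\theta_\omega-m\omega),\qquad
\dot\cK_\alpha=-\int\dot\varphi\,(\rho_\omega-c\omega-\alpha\theta_\omega).
\end{equation}

The space $\cR$ of round metrics is a hyperbolic $3$-space, and $\cK=0$ on it. Its tangent vectors at $\omega$ are the forms $\ddb v$, where $v$ is a linear function of $\mathbf x$. By \eqref{eq:first}, \emph{the pair $(P,\phi)$ is balanced if and only if $\cM|_\cR$ has a critical point}.

Let $\Gamma$ be the group of automorphisms $g$ of $\PP^1$ such that $g^*(P,\phi)\cong(P,\phi)$. For $g\in\Gamma$ we have $\theta_{g^*\omega}=g^*\theta_\omega$. Hence
\[
\chi(g)=\cM(g^*\omega)-\cM(\omega)
\]
is independent of $\omega$, and defines a homomorphism $\chi\colon\Gamma\to\RR$. The functional $\cK$ is invariant under all automorphisms of $\PP^1$.

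\begin{lemma}\label{lem:second}
Along a smooth path of potentials, put $v=\dot\varphi$, $X=\nabla^{1,0}v$ and $s=h^{-1}\dot h$, where $h=h_\omega$. Then
\[
\ddot\cN=\int(\ddot\varphi-|\partial v|^2)\,\theta_\omega+Q_\omega(v),
\]
where
\[
Q_\omega(v)=\|\dbar s-\mu_h\dbar v\|^2+\|s\phi-X\lrcorner\,\partial_h\phi\|^2 .
\]
If $X$ is holomorphic and non-zero and $Q_\omega(v)=0$, then $X$ generates a subgroup $\CC^*\subset\Gamma$ whose unit circle preserves $\omega$.
\end{lemma}

\begin{proof}
By \eqref{eq:var}, $\ddot\cN=\int\ddot\varphi\,\theta_\omega+B$ with $B=\int v\,\ddb\langle\mu_h,s\rangle$. Differentiate the vortex equation, pair the result with $s$ and integrate. This gives
\[
\|\dbar s\|^2+\|s\phi\|^2=-B .
\]
Integrating by parts once and using \eqref{eq:dmu}, we also have
\[
-B=\int\big[(\dbar s,\mu_h\dbar v)+(s\phi,X\lrcorner\,\partial_h\phi)\big]\omega .
\]
Finally, $|\partial v|^2\theta_\omega=(|\mu_h\dbar v|^2+|X\lrcorner\,\partial_h\phi|^2)\omega$. Expanding the squares, we get $Q_\omega(v)=B+\int|\partial v|^2\theta_\omega$, which is the formula.

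Suppose that $X$ is holomorphic and $Q_\omega(v)=0$, and consider the lift $\nabla_X-s$ of $X$ to $P$. By the vortex equation, the identity $\dbar s=\mu_h\dbar v$ says that this lift is holomorphic. The identity $s\phi=X\lrcorner\,\partial_h\phi$ says that it preserves $\phi$. So the complex flow of $X$ lies in $\Gamma$. Since $v$ is real, the imaginary part of $X$ is a Killing field, and it generates a circle.
\end{proof}

Recall that $\ddot\cE=\int(\ddot\varphi-|\partial v|^2)\omega$ and
\[
\ddot\cK=\|\dbar X\|^2-\int(\ddot\varphi-|\partial v|^2)(\rho_\omega-4\pi\omega).
\]
Thus $\ddot\cM=Q_\omega(v)\geq0$ along smooth geodesics, that is, when $\ddot\varphi=|\partial v|^2$. This applies in particular to the geodesics of $\cR$. At a solution, the Hessian of $\cK_\alpha$ is
\begin{equation}\label{eq:hessian}
\|\dbar X\|^2+\alpha Q_\omega(v).
\end{equation}

We will use the following known results. Any two smooth potentials are joined by a weak geodesic $\varphi_t$. It has bounded Laplacian, it is convex in $t$, and $\cE$ is affine along it. It is a $C^1$-limit of smooth paths with the same end points which satisfy $\ddot\varphi>|\partial\dot\varphi|^2$ \cite{Ch}. The functional $\Ent-4\pi J$ is convex along $\varphi_t$, and its right derivative at $t=0$ is at least $-\int\dot\varphi\,(\rho_\omega-4\pi\omega)$ \cite[Theorem 1.1 and Lemma 3.5]{BB}.

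Since $\theta_\omega\geq0$, we have $|\cN(\varphi)-\cN(\varphi')|\leq m\sup|\varphi-\varphi'|$. So $\cN$ extends to uniform limits of potentials, and $\cK_\alpha$ is defined along weak geodesics.

\begin{proposition}\label{prop:convex}
The functional $\cK_\alpha$ is convex along weak geodesics, and every solution minimizes it.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:second}, $\cN$ is convex along the approximating paths. In the limit it is convex along $\varphi_t$, and $\cN(\varphi_t)-\cN(\varphi_0)\geq t\int\dot\varphi\,\theta_\omega|_{t=0}$. Adding the corresponding statements for $\cK$ and $\cE$, we see that $\cK_\alpha$ is convex, and that its right derivative at $t=0$ is at least the expression in \eqref{eq:first}.
\end{proof}

\subsection{Concavity in the area form}

Put $c_\pm=\max(\pm c,0)$, and choose $f$ with $\ddb f=\alpha(\theta_0-m\omega_0)$. Then
\begin{equation}\label{eq:split}
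\cK_\alpha=\Ent+c_-J+\cC,\qquad
\cC(\omega)=-c_+J(\omega)+\alpha\cV(\omega)+\int f\,(\omega-\omega_0).
\end{equation}
As a function of the measure $\omega$, the functional $J$ is convex, with derivative $-\varphi_\omega$. The functional $\cV$ is a minimum of affine functions. Therefore $\cC$ is concave. More precisely, let
\[
\Phi_\omega=c_+\varphi_\omega+\alpha\Psi(h_\omega)+f+\text{const},
\]
where the constant is chosen so that $\int\Phi_\omega\,\omega=\cC(\omega)$. Then
\begin{equation}\label{eq:tangent}
\cC(\omega')\leq\int\Phi_\omega\,\omega'\qquad\text{for all metrics }\omega'.
\end{equation}
When $c\geq0$ we also have
\begin{equation}\label{eq:psh}
4\pi\omega_0+\ddb\Phi_\omega=c\omega+\alpha\theta_\omega\geq0 .
\end{equation}

Let $T\omega$ be the unique metric such that
\[
\log(T\omega/\omega_0)=c_-\varphi_{T\omega}-\Phi_\omega+\text{const}.
\]
This is an explicit formula when $c\geq0$, and the Aubin--Yau equation when $c<0$. The fixed points of $T$ are exactly the solutions. The map $T$ is a variant of the Ricci iteration \cite{Ru}.

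Let $\mathcal F(\omega')=\Ent(\omega')+c_-J(\omega')+\int\Phi_\omega\,\omega'$. The definition of $T\omega$ and the convexity of $J$ give $\mathcal F(\omega)-\mathcal F(T\omega)\geq\Ent(\omega|T\omega)$. By \eqref{eq:tangent},
\begin{equation}\label{eq:descent}
\cK_\alpha(T\omega)\leq\cK_\alpha(\omega)-\Ent(\omega|T\omega).
\end{equation}

\begin{lemma}\label{lem:compact}
Let $\mathcal S$ be either the set of all metrics, or the set of metrics invariant under a circle in $\Gamma$. If $\omega_j\in\mathcal S$ is a minimizing sequence for $\cK_\alpha|_{\mathcal S}$ with bounded potentials, then a subsequence of the potentials converges uniformly to the potential of a solution. Moreover, any set of solutions with bounded potentials is precompact in $C^\infty$.
\end{lemma}

\begin{proof}
Suppose that $\varphi_\omega$ is bounded. By \eqref{eq:C0}, so is $\osc\Phi_\omega$. The maximum principle gives $|\log(T\omega/\omega_0)|\leq\osc\Phi_\omega$. By Proposition \ref{prop:vortex} and elliptic regularity, $T^2\omega$ is then bounded in $C^{1,\gamma}$. Inductively, $T^k\omega$ is bounded in $C^{k-1}$ and bounded away from zero. This proves the last statement.

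Next, let $w$ be the function $\frac1{2\pi}\log d(p,\cdot)^2$ minus its mean with respect to $T\omega$. Since $T\omega\leq C\omega_0$, we have $\log\int e^{\lambda w}\,T\omega\leq C\lambda^2$ for $|\lambda|\leq1$. By \eqref{eq:green} and \eqref{eq:gibbs},
\begin{equation}\label{eq:close}
\sup|\varphi_\omega-\varphi_{T\omega}|\leq\lambda^{-1}\Ent(\omega|T\omega)+C\lambda,
\qquad0<\lambda\leq1 .
\end{equation}

The infimum of $\cK_\alpha|_{\mathcal S}$ is finite, because $\Ent\geq0$ and the other terms are bounded along $\omega_j$. The map $T$ preserves $\mathcal S$. By \eqref{eq:descent}, each sequence $(T^k\omega_j)_j$ is minimizing, and $\Ent(T^k\omega_j|T^{k+1}\omega_j)\to0$ as $j\to\infty$.

Pass to a subsequence along which $\varphi_{T\omega_j}$ converges uniformly. By \eqref{eq:close}, the potentials of $T^k\omega_j$ have the same uniform limit for every $k\geq0$. The bounds above show that this limit is the potential of a smooth metric $\omega_\infty\in\mathcal S$, and that $T^2\omega_j\to\omega_\infty$ uniformly. So $\omega_\infty$ minimizes $\cK_\alpha|_{\mathcal S}$, and \eqref{eq:descent} gives $T\omega_\infty=\omega_\infty$.
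\end{proof}

Lemma \ref{lem:compact} also applies to minimizing sequences of points on weak geodesics. Indeed, such a point is a measure with bounded density. Its heat-kernel regularizations are smooth metrics, whose potentials converge uniformly and whose entropies converge.

\subsection{Uniqueness and the obstruction}

\begin{proof}[Proof of Theorem \ref{th:main} \textup{(1)}]
Let $\omega_*$ be a solution, and let $N$ be the kernel of the Hessian \eqref{eq:hessian}, modulo constants. The linearization of $\rho_\omega-c\omega-\alpha\theta_\omega$ at $\omega_*$ is self-adjoint, and it is a compact perturbation of an elliptic operator of order four. By the Implicit Function Theorem, the solutions near $\omega_*$ lie on a graph over a neighbourhood of $0$ in $N$.

By Lemma \ref{lem:second}, the gradient flow of each $v\in N$ lies in $\Gamma$. Pulling back $\omega_*$ by these flows gives a family of solutions with tangent space $N$, which must fill the graph near the origin. So all solutions near $\omega_*$ lie in its $\Gamma$-orbit, and $\omega_*$ is isolated if $N=0$.

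Join two solutions by a weak geodesic. By Proposition \ref{prop:convex} it consists of minimizers. By Lemma \ref{lem:compact} it is a path of solutions, continuous in $C^\infty$. Hence it stays in one $\Gamma$-orbit. Together with the uniqueness of vortices, this proves the uniqueness statement. It also shows that $\omega_*$ is the only solution when $N=0$.

Suppose now that $N\neq0$, so that $\Gamma$ contains a subgroup $\CC^*$. Since $\cK_\alpha$ is bounded below, $\chi=0$. Thus $\cM|_\cR$ is invariant under the rotations about a geodesic of $\cR$ and under the translations along it. Its gradient vanishes on this geodesic, and $(P,\phi)$ is balanced.

Suppose finally that $N=0$. We claim that $\cM|_\cR$ is proper, and so has a minimum. Otherwise there are $\omega_j\in\cR$ with $\cK_\alpha(\omega_j)\leq C$ and $\osc\varphi_{\omega_j}\to\infty$. Let $\varphi_*+u_t$ be the weak geodesic from $\omega_*$ to $\omega_j$, with $u_0=0$. As $\cE$ is affine and $u_t$ is convex in $t$,
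\[
\sup u_t\geq\cE(\varphi_*+u_t)-\cE(\varphi_*)=\frac t2\int u_1(\omega_*+\omega_j),
\qquad\inf u_t\leq t\inf u_1 .
\]
Since $\ddb u_1\geq-\omega_*$, it follows that
\[
\osc u_t\geq\frac t2\int(u_1-\inf u_1)\,\omega_*\geq\frac t2(\osc u_1-C).
\]
So there are times $t_j\to0$ at which $\osc u_{t_j}=1$. By convexity, the corresponding points form a minimizing sequence. Lemma \ref{lem:compact} then gives a solution different from $\omega_*$, a contradiction.
\end{proof}

\section{Existence of gravitating vortices}\label{sec:existence}

To prove Theorem \ref{th:main} (2), assume that $c\geq0$ and choose $\omega_0$ to be a critical point of $\cM|_\cR$. We distinguish two cases, according to whether the Hessian of $\cM|_\cR$ at $\omega_0$ is non-degenerate.

\subsection{The non-degenerate case}

Let $p\in\PP^1$ and $0<r\leq1$. In a coordinate $z$ centred at $p$, obtained from the standard one by a rotation, put
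\[
\omega_{p,r}=\tfrac1{2\pi}\ddb\log(r^2+|z|^2).
\]
These metrics exhaust $\cR$, and their distance from $\omega_0$ is proportional to $\log(1/r)$. The substitution $z=rw$ gives
\begin{equation}\label{eq:entround}
\Ent(\omega_{p,r})=2\log\frac1r+2\int\log\frac{1+r^2|w|^2}{1+|w|^2}\,\omega_0(w)\leq2\log\frac1r .
\end{equation}

The next lemma is the step from round metrics to all metrics. Jensen's inequality enters in the manner of Brezis and Merle \cite{BM}.

\begin{lemma}\label{lem:dyadic}
Let $0<\epsilon<1$ and $1<q<1/(1-\epsilon)$. Suppose that $\Phi$ is smooth, that $4\pi\omega_0+\ddb\Phi\geq0$, and that
\[
\int\Phi\,\omega_{p,r}\geq2(1-\epsilon)\log r-A\qquad\text{for all }p\in\PP^1,\ 0<r\leq1 .
\]
Then $\int e^{-q\Phi}\omega_0\leq C(q,\epsilon,A)$.
\end{lemma}

\begin{proof}
The measure $\nu=2\omega_0+\frac1{2\pi}\ddb\Phi$ is non-negative and has mass $2$. For some constant $a$ we have $\Phi(p)=a+\int\log d(p,y)^2\,d\nu(y)$. Put
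\[
\Phi_r(p)=a+\int\log\big(d(p,y)^2+r^2\big)\,d\nu(y).
\]
In the coordinate centred at $p$ we have $d(z,y)^2\leq|z-y|^2/(1+|y|^2)$ and $\int\log|z-y|^2\,\omega_{p,r}(z)=\log(|y|^2+r^2)$. Hence $\int\Phi\,\omega_{p,r}\leq\Phi_r(p)$, and so
\begin{equation}\label{eq:Phir}
e^{-q\Phi_r(p)}\leq e^{qA}\,r^{-2q(1-\epsilon)}.
\end{equation}

Let $\delta=1/(2q)$. For $r=2^{-k}$ with $k\geq1$, let $U_k$ be the set of points $p$ such that
\[
\nu(B(p,r))\leq\delta<\nu(B(p,2r)).
\]
These sets cover $\PP^1$, because $\nu$ has no atoms. By Fubini's theorem,
\[
\omega_0(U_k)\leq\delta^{-1}\int\nu(B(p,2r))\,\omega_0(p)\leq8r^2/\delta .
\]
For $p\in U_k$,
\[
\Phi_r(p)-\Phi(p)\leq2\log2+\int_{B(p,r)}\log\frac{r^2}{d(p,y)^2}\,d\nu(y).
\]
The restriction of $\nu/\delta$ to $B(p,r)$ has mass at most one, and $2q\delta=1$. So Jensen's inequality gives
\[
e^{q(\Phi_r(p)-\Phi(p))}\leq4^q\Big(1+\frac1\delta\int_{B(p,r)}\frac r{d(p,y)}\,d\nu(y)\Big).
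\]
Since $\int_{B(y,r)}r\,d(\cdot,y)^{-1}\omega_0=2r^2$, the integral of the right-hand side over $U_k$ is at most $Cr^2$. With \eqref{eq:Phir} we obtain
\[
\int_{U_k}e^{-q\Phi}\omega_0\leq C\,4^{-k(1-q(1-\epsilon))},
\]
and these bounds are summable in $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} \textup{(2)}, non-degenerate case]
The function $\cM|_\cR$ is convex and has a non-degenerate minimum at $\omega_0$. So there is $0<\epsilon<1$ such that $\alpha\cM(\omega_{p,r})\geq2\epsilon\log(1/r)-A$ for all $p$ and $r$. Let $\omega$ be any metric. By \eqref{eq:split}, \eqref{eq:tangent} and \eqref{eq:entround},
\[
\int\Phi_\omega\,\omega_{p,r}\geq\cC(\omega_{p,r})
=\alpha\cM(\omega_{p,r})-\Ent(\omega_{p,r})\geq2(1-\epsilon)\log r-A .
\]
By \eqref{eq:psh}, Lemma \ref{lem:dyadic} applies to $\Phi_\omega$, with constants independent of $\omega$. Taking $w=-q\Phi_\omega$ in \eqref{eq:gibbs}, we obtain
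\[
\cK_\alpha(\omega)=\Ent(\omega)+\int\Phi_\omega\,\omega\geq\Big(1-\frac1q\Big)\Ent(\omega)-C .
\]
So a minimizing sequence has bounded entropy. By \eqref{eq:green}, and \eqref{eq:gibbs} with $w=-\log d(p,\cdot)$, it has bounded potentials. Lemma \ref{lem:compact} now gives a solution.
\end{proof}

\subsection{The symmetric case}

\begin{proof}[Proof of Theorem \ref{th:main} \textup{(2)}, degenerate case]
By Lemma \ref{lem:second}, after a rotation, $\Gamma$ contains all the maps $z\mapsto az$. Since $\omega_0$ is critical for $\cM|_\cR$, the homomorphism $\chi$ vanishes on them. So $\cK_\alpha$ is invariant under these maps. We minimize it over the $S^1$-invariant metrics.

Write such a metric as $\omega=\frac1{2\pi}\ddb U(\log|z|^2)$, where $U'$ has range $(0,1)$. Let $u(x)$, $x\in[0,1]$, be the Legendre transform of $U$. Then $u=u_0+w$, where $u_0=x\log x+(1-x)\log(1-x)$ corresponds to $\omega_0$ and $w\in C^\infty[0,1]$. The following facts are standard \cite{Do}. The potential of $\omega$ has oscillation $\frac1{2\pi}\osc w$. The path $u_0+tw$ is a smooth geodesic with initial velocity $-w/2\pi$. The maps $z\mapsto az$ add linear functions to $u$. Finally,
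\[
\cK(\omega)=-\int_0^1\log y\,dx+w(0)+w(1)-2\int_0^1w\,dx,\qquad y=x(1-x)u''.
\]

Write $\theta_0=e(x)\,\omega_0$, where $x=|z|^2/(1+|z|^2)$ and $e\geq0$. The convexity of $\cM$ along $u_0+tw$ gives
\[
\cM(\omega)\geq-\frac1{2\pi}\int_0^1w\,(e-m)\,dx .
\]
Therefore
\[
\cK_\alpha(\omega)\geq-\int_0^1\log y\,dx+w(0)+w(1)-\int_0^1kw\,dx,
\qquad k=\frac{c+\alpha e}{2\pi}\geq0 .
\]
We have $\int k\,dx=2$. The balancing condition gives $\int xk\,dx=1$. So the solution of
\[
-\Theta''=k,\qquad\Theta(0)=\Theta(1)=0
\]
satisfies $\Theta'(0)=1$ and $\Theta'(1)=-1$. It follows that
\[
w(0)+w(1)-\int_0^1kw\,dx=\int_0^1\Theta\,w''\,dx .
\]
The function $\Theta$ is concave, so $\epsilon x(1-x)\leq\Theta\leq2x(1-x)$ for some $\epsilon>0$. Hence
\[
\cK_\alpha(\omega)\geq\int_0^1(\epsilon y-\log y)\,dx-2\geq\frac\epsilon2\int_0^1y\,dx-C .
\]

Using the maps $z\mapsto az$, normalize a minimizing sequence so that $u(\frac12)=u'(\frac12)=0$. Then $0\leq u\leq u(0)+u(1)\leq2\int y\,dx$, which is bounded. So the potentials are bounded, and Lemma \ref{lem:compact} gives a solution.
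\end{proof}

\subsection{Negative topological constant}

\begin{proposition}\label{prop:sharp}
Let $G=\CC^*$, $M=\CC$ and $\mu=|\phi|^2-\tau$. Let $\phi=z^n\in H^0(\cO(2n))$, with $n\geq1$ and $\tau>4\pi n$. This pair is balanced, but \eqref{eq:GV} has no solution of area one if
\[
-c>16\pi^2n^2\alpha .
\]
For each $c<0$ and each $r\geq1$, there are balanced triples of ranks $(r,r)$, with rational $t_i$ and topological constant $c$, which admit no solution.
\end{proposition}

\begin{proof}
Vortices exist because $\tau>2\pi\deg\cO(2n)$ (see \cite[Theorem 3.3]{AGG2} and the references there). The pair is balanced by its symmetries $z\mapsto e^{i\vartheta}z$ and $z\mapsto1/z$. Here $c=4\pi(1-\alpha\tau n)$.

Let $\varphi_\varrho$ be the normalized potential of $\omega_{0,\varrho}$, and put $J_\varrho=J(\omega_{0,\varrho})$. Then $\Ent(\omega_{0,\varrho})=4\pi J_\varrho\to\infty$ as $\varrho\to0$. Take
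\[
\omega=\tfrac12(\omega_0+\omega_{0,\varrho}),\qquad h=h_0e^s,\qquad s=-2\pi n\varphi_\varrho .
\]
Then $\Ent(\omega)\leq2\pi J_\varrho$ and $J(\omega)=J_\varrho/4$. The function $|\phi|_h^2$ is bounded uniformly in $\varrho$, and $s$ is bounded in $L^1$. In this model $\Psi(h)=|\phi|_h^2-|\phi|_{h_0}^2-\tau s$ and $\cD_0(h)=\int s\,iF_{h_0}+\frac12\int i\partial s\wedge\dbar s$. Hence
\[
\cV(\omega)\leq\cD(h,\omega)\leq(4\pi^2n^2-2\pi n\tau)J_\varrho+C .
\]
By \eqref{eq:split},
\[
\cK_\alpha(\omega)\leq\Big(\frac c4+4\pi^2n^2\alpha\Big)J_\varrho+C\longrightarrow-\infty .
\]
By Proposition \ref{prop:convex} there is no solution.

For a given $c<0$, the hypotheses hold when $\tau$ is large and $\alpha$ is determined by $c$. Take $\tau\in2\pi\mathbb Q$. The direct sum of $r$ copies of the triple $z^n\colon\cO(-n)\to\cO(n)$, with $\tau_1=-\tau_2=\tau/2$, has energy density $\frac r2\theta_\omega$. With coupling constant $2\alpha/r$, it gives the same equation for $\omega$.
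\end{proof}

\section{Balanced vortices and Geometric Invariant Theory}\label{sec:GIT}

\subsection{The moduli space and its polarization}

For a quiver sheaf $E$, put
\[
\vartheta(E)=\sum_i(\deg E_i-t_i\rk E_i).
\]
A quiver bundle is \emph{$t$-semistable} if $\vartheta(E)=0$ and $\vartheta(E')\leq0$ for all quiver subsheaves $E'$. Stability and polystability are defined in the usual way. A quiver bundle admits a vortex if and only if it is $t$-polystable \cite{BG,AG}. Projective moduli spaces were constructed in \cite{Sc}.

We need to know the polarization exactly. On $\PP^1$ this is achieved by the functorial method of \'Alvarez-C\'onsul and King \cite{AK} (compare \cite{Ma}). Fix an integer $n\geq-\min t_i$, and let $S=H^0(\cO(1))$. A \emph{module} $W$ consists of a Kronecker module $A_i\otimes S\to B_i$ for each vertex, and a morphism of Kronecker modules for each arrow. Put
\[
\vartheta(W)=\sum_i\big((n+1+t_i)\dim A_i-(n+t_i)\dim B_i\big),
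\]
and define semistability of modules by the same inequalities. A quiver bundle $E$ gives a module $W(E)$, with $A_i=H^0(E_i(n-1))$ and $B_i=H^0(E_i(n))$.

\begin{lemma}\label{lem:king}
The functor $E\mapsto W(E)$ is an equivalence between $t$-semistable quiver bundles and semistable modules.
\end{lemma}

\begin{proof}
Call $E$ \emph{regular} if all line bundle summands of the $E_i$ have degree at least $-n$. In this case $\vartheta(W(E))=\vartheta(E)$. For any $E$, the summands of degree at least $-n$ span a quiver subbundle $E_+$, and $W(E_+)=W(E)$. We have $\vartheta(E/E_+)<0$ unless $E=E_+$. In particular, semistable bundles are regular.

We recall Kronecker's classification \cite[Section VIII.7]{ARS}. An indecomposable Kronecker module has dimensions $(k,k+1)$, $(k,k)$ or $(k+1,k)$. Those of the first type come from the bundles $\cO(k-n)$, and $W$ is fully faithful on their direct sums. There are no non-zero morphisms from the last two types to the first.

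So, in any module, the summands of the last two types span a submodule. This submodule has $\vartheta>0$ unless it is zero. Hence every semistable module has the form $W(E)$ with $E$ regular. The same is true of every submodule of such a $W(E)$.

Let $E$ be regular. A submodule $W(E')\subset W(E)$ comes from a morphism $E'\to E$ whose kernel $N$ satisfies $H^0(N_i(n))=0$ for all $i$. Thus $\vartheta(N)\leq0$, and $\vartheta(E')$ is at most $\vartheta$ of the image. So $W(E)$ is semistable if $E$ is. Conversely, a subsheaf $E'\subset E$ gives the submodule $W(E'_+)$, and $\vartheta(E')\leq\vartheta(E'_+)$. So $E$ is semistable if $W(E)$ is.
\end{proof}

The moduli space $Y$ is therefore King's quotient \cite{Ki} of the affine variety of modules with the given dimensions. It is projective, since there are no oriented cycles. Its points are the isomorphism classes of $t$-polystable quiver bundles. It carries the ample $\mathbb Q$-line bundle with fibres
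\begin{equation}\label{eq:L}
\cL_E=\bigotimes_i(\det B_i)^{n+t_i}\otimes(\det A_i)^{-(n+1+t_i)}.
\end{equation}
Formally, this is $\bigotimes_i\det R\Gamma(E_i(-1-t_i))^{-1}$. The group $\SL$ acts on $(Y,\cL)$ through $S$, and this is the action by push-forward of bundles. Our normalization $V=1$ multiplies all the $\phi_a$ by a constant. This is an equivariant automorphism of $(Y,\cL)$, so it does not affect Theorem \ref{th:GIT}.

\subsection{The centre of mass and Mumford's weight}

For $y\in Y$, let $\theta(y)$ be the energy density of the vortex for $\omega_0$ on the polystable representative of $y$.

\begin{lemma}\label{lem:cont}
The form $\theta(y)$ depends continuously on $y\in Y$.
\end{lemma}

\begin{proof}
For a vortex we have
\[
\ddb|\phi|^2=\big(|\partial_h\phi|^2+|\mu_h|^2+\langle\tau,\mu_h\rangle\big)\omega_0 .
\]
So $|\mu_h|\leq|\tau|$ at a maximum of $|\phi|^2$. Number the vertices so that the numbers increase along arrows. Then $|\phi|^2\leq\sum_ii\tr(\mu_i+\tau_i)$. Thus $\phi$ and $F_h$ are bounded uniformly over $Y$.

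Let $y_j\to y$. By Uhlenbeck compactness and elliptic regularity, a subsequence of the vortices converges smoothly, modulo unitary gauge transformations, to a vortex on a polystable quiver bundle $E$. The groups $H^1(E_i(n-1))$ and $H^1(E_i(n))$ vanish along the sequence and in the limit. So the spaces $A_i$ and $B_i$ converge, and in suitable bases the modules converge to $W(E)$. Hence $E$ represents $y$, and $\theta(y_j)\to\theta(y)$.
\end{proof}

Let $\lambda_a(z)=az$, and recall that $x=|z|^2/(1+|z|^2)$.

\begin{lemma}\label{lem:weight}
Suppose that $y\in Y$ is fixed by all $\lambda_a$, and that $\lambda_a$ acts on $\cL_y^{-1}$ with weight $w$. Then
\[
\int\big(x-\tfrac12\big)\,\theta(y)=4\pi^2w .
\]
\end{lemma}

\begin{proof}
Let $E$ be the polystable representative of $y$. The algebraic group of automorphisms of $W(E)$ which cover some $\lambda_a$ surjects onto $\CC^*$. So the vector field $X=z\partial_z$ lifts to holomorphic first-order operators $D_i$ on the $E_i$ which commute with the $\phi_a$.

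Write $D=\nabla_X+\xi$, and note that $X=\nabla^{1,0}(x/2\pi)$. As in Lemma \ref{lem:second},
\[
\dbar\xi=-\tfrac1{2\pi}\mu_h\,\dbar x,\qquad\xi\phi=-X\lrcorner\,\partial_h\phi .
\]
Put $\theta(y)=e\,\omega_0$, $b=\langle\mu_h,\xi\rangle$ and $q=\frac12\langle\xi,\xi\rangle$. By \eqref{eq:dmu},
\[
\dbar b=-\tfrac1{2\pi}e\,\dbar x,\qquad\dbar q=-\tfrac1{2\pi}b\,\dbar x .
\]
The averages of $e,b,q$ over circles, as functions of $x$, therefore satisfy $b'=-e/2\pi$ and $q'=-b/2\pi$. At the poles $z=0,\infty$ we have $\xi\phi=0$, so that $b=-2\pi\sum t_i\tr\xi_i$ there. Integrating by parts in $x$,
\begin{equation}\label{eq:loc}
\int\big(x-\tfrac12\big)\theta(y)
=2\pi^2\sum_i\tr\big[t_i(\xi_i(0)+\xi_i(\infty))+\xi_i(0)^2-\xi_i(\infty)^2\big].
\end{equation}

Consider now a line bundle with a lift $D$ such that $\xi(0)=u$ and $\xi(\infty)=v$. It has degree $v-u$. After twisting by $\cO(k)$ with its $\SL$-linearization, the eigenvalues of $D$ on the space of sections are $u-\frac k2,\,u-\frac k2+1,\dots,v+\frac k2$. Their sum is $\frac12\big(v^2-u^2+(k+1)(u+v)\big)$.

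Each $E_i$ is filtered by $D$-invariant subbundles with line bundle quotients of degree at least $-n$. Hence, for $k\geq n-1$,
\[
\tr\big(D|H^0(E_i(k))\big)=\tfrac12\tr\big[\xi_i(\infty)^2-\xi_i(0)^2+(k+1)(\xi_i(0)+\xi_i(\infty))\big].
\]
By \eqref{eq:L}, the right-hand side of \eqref{eq:loc} is $4\pi^2$ times the weight of $D$ on $\cL_y$. Since $D$ generates the pull-back of sections, this is the weight of the push-forward on $\cL_y^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:GIT}]
Both conditions imply that $E$ is $t$-polystable, so we assume this. Let $y\in Y$ be its point. Given $p\in\PP^1$, use a rotated coordinate centred at $p$, and let $w(y,p)$ be the weight of $\lambda_a$ on $\cL^{-1}$ at the point $\lim_{a\to\infty}\lambda_a\cdot y$. By the Hilbert--Mumford criterion \cite{MFK}, $y$ is semistable if and only if $w(y,p)\geq0$ for all $p$. It is stable if and only if all these inequalities are strict.

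Consider the geodesic ray $\omega_t=\lambda_a^*\omega_0$ in $\cR$, where $a=e^{t/2}$. Its velocity is $\lambda_a^*x/2\pi$. By \eqref{eq:first} and Lemmas \ref{lem:cont} and \ref{lem:weight},
\[
\frac d{dt}\cM(\omega_t)=\frac1{2\pi}\int\big(x-\tfrac12\big)\,\theta(\lambda_a\cdot y)
\longrightarrow2\pi\,w(y,p)\qquad(t\to\infty).
\]
So Mumford's weights are, up to the factor $2\pi$, the slopes at infinity of the convex function $\cM|_\cR$.

If $y$ is stable, then $\cM|_\cR$ is proper and has a minimum. If $y$ is polystable but not stable, its stabilizer contains a torus, which we may conjugate to $\{\lambda_a\}$. This torus acts on $\cL_y$ with weight zero, because $y$ is semistable. By Lemma \ref{lem:weight} and the $S^1$-invariance of $\theta(y)$, we get $\int\mathbf x\,\theta(y)=0$. In both cases $E$ is balanced.

Conversely, suppose that $\cM|_\cR$ has a critical point, which we may take to be $\omega_0$. All slopes are then non-negative, so $y$ is semistable. If the Hessian at $\omega_0$ is non-degenerate, all slopes are positive and $y$ is stable. Otherwise, by Lemma \ref{lem:second}, $y$ is fixed by a maximal torus of $\SL$, necessarily with weight zero. A lift of $y$ to the affine cone is then fixed by a maximal torus, so its orbit is closed. Thus $y$ is polystable.

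The remaining assertions follow from Theorem \ref{th:main}, since the points of $Y/\!\!/\SL$ correspond to the polystable orbits.
\end{proof}

\begin{example}\label{ex:wall}
Take $t_1=-t_2=t$. Let $E$ be a direct sum of triples $\phi_j\colon\cO(-n_j)\to\cO(n_j)$, with $\phi_j\neq0$ and $t>n_j$. If $k_j$ is the order of vanishing of $\phi_j$ at $p$, formula \eqref{eq:loc} gives
\[
w(y,p)=\sum_j(t-n_j)(n_j-k_j).
\]
For a single summand we recover Yang's condition on the multiplicities. Now take two summands, with $n_1=2$ and $n_2=1$. Let $\phi_1$ vanish to order four at $p$, and let $\phi_2$ have two simple zeros elsewhere. Then $w(y,p)=3-t$, and the weight at every other point is positive.

For $2<t<3$, the Einstein--Bogomol'nyi equations therefore have a solution, although four of the six zeros of $\det\phi$ coincide. For $t>3$ there is no solution, for any value of the coupling constant.
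\end{example}

\begin{thebibliography}{99}

\bibitem{AGG1} L. \'Alvarez-C\'onsul, M. Garcia-Fernandez and O. Garc\'ia-Prada, \emph{Coupled equations for K\"ahler metrics and Yang--Mills connections}, Geom. Topol. \textbf{17} (2013), 2731--2812.

\bibitem{AGG2} L. \'Alvarez-C\'onsul, M. Garcia-Fernandez and O. Garc\'ia-Prada, \emph{Gravitating vortices, cosmic strings, and the K\"ahler--Yang--Mills equations}, Comm. Math. Phys. \textbf{351} (2017), 361--385.

\bibitem{AGG3} L. \'Alvarez-C\'onsul, M. Garcia-Fernandez and O. Garc\'ia-Prada, \emph{On the K\"ahler--Yang--Mills--Higgs equations}, Pure Appl. Math. Q. \textbf{15} (2019), 1181--1217.

\bibitem{AGGPY} L. \'Alvarez-C\'onsul, M. Garcia-Fernandez, O. Garc\'ia-Prada, V. P. Pingali and C.-J. Yao, \emph{Gravitating vortices and symplectic reduction by stages}, arXiv:2406.03639.

\bibitem{AG} L. \'Alvarez-C\'onsul and O. Garc\'ia-Prada, \emph{Hitchin--Kobayashi correspondence, quivers, and vortices}, Comm. Math. Phys. \textbf{238} (2003), 1--33.

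\bibitem{AK} L. \'Alvarez-C\'onsul and A. King, \emph{A functorial construction of moduli of sheaves}, Invent. Math. \textbf{168} (2007), 613--666.

\bibitem{ARS} M. Auslander, I. Reiten and S. Smal\o, \emph{Representation theory of Artin algebras}, Cambridge University Press, 1995.

\bibitem{BS} S. Bando and Y.-T. Siu, \emph{Stable sheaves and Einstein--Hermitian metrics}, in: Geometry and analysis on complex manifolds, World Scientific, 1994, 39--50.

\bibitem{Be} R. J. Berman, \emph{A thermodynamical formalism for Monge--Amp\`ere equations, Moser--Trudinger inequalities and K\"ahler--Einstein metrics}, Adv. Math. \textbf{248} (2013), 1254--1297.

\bibitem{BB} R. J. Berman and B. Berndtsson, \emph{Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics}, J. Amer. Math. Soc. \textbf{30} (2017), 1165--1196.

\bibitem{BG} S. B. Bradlow and O. Garc\'ia-Prada, \emph{Stable triples, equivariant bundles and dimensional reduction}, Math. Ann. \textbf{304} (1996), 225--252.

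\bibitem{BM} H. Brezis and F. Merle, \emph{Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions}, Comm. Partial Differential Equations \textbf{16} (1991), 1223--1253.

\bibitem{Ch} X. X. Chen, \emph{The space of K\"ahler metrics}, J. Differential Geom. \textbf{56} (2000), 189--234.

\bibitem{CGS} K. Cieliebak, A. R. Gaio and D. A. Salamon, \emph{$J$-holomorphic curves, moment maps, and invariants of Hamiltonian group actions}, Int. Math. Res. Not. (2000), 831--882.

\bibitem{CG} A. Comtet and G. W. Gibbons, \emph{Bogomol'nyi bounds for cosmic strings}, Nuclear Phys. B \textbf{299} (1988), 719--733.

\bibitem{DR} T. Darvas and Y. A. Rubinstein, \emph{Tian's properness conjectures and Finsler geometry of the space of K\"ahler metrics}, J. Amer. Math. Soc. \textbf{30} (2017), 347--387.

\bibitem{Do} S. K. Donaldson, \emph{Scalar curvature and stability of toric varieties}, J. Differential Geom. \textbf{62} (2002), 289--349.

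\bibitem{FPY} M. Garcia-Fernandez, V. P. Pingali and C.-J. Yao, \emph{Gravitating vortices with positive curvature}, Adv. Math. \textbf{388} (2021), 107851.

\bibitem{GP} O. Garc\'ia-Prada, \emph{K\"ahler--Yang--Mills equations and vortices}, SIGMA \textbf{20} (2024), 032.

\bibitem{Ki} A. D. King, \emph{Moduli of representations of finite dimensional algebras}, Quart. J. Math. \textbf{45} (1994), 515--530.

\bibitem{Ma} A. Maiorana, \emph{Moduli of semistable sheaves as quiver moduli}, arXiv:1709.05555.

\bibitem{MFK} D. Mumford, J. Fogarty and F. Kirwan, \emph{Geometric Invariant Theory}, third edition, Springer, 1994.

\bibitem{Mu} I. Mundet i Riera, \emph{A Hitchin--Kobayashi correspondence for K\"ahler fibrations}, J. Reine Angew. Math. \textbf{528} (2000), 41--80.

\bibitem{Pi} V. P. Pingali, \emph{Non-abelian symmetric critical gravitating vortices on a sphere}, arXiv:2404.18103.

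\bibitem{PY} V. P. Pingali and C.-J. Yao, \emph{Uniqueness for the K\"ahler--Yang--Mills equations}, arXiv:2608.24532.

\bibitem{Ru} Y. A. Rubinstein, \emph{Some discretizations of geometric evolution equations and the Ricci iteration on the space of K\"ahler metrics}, Adv. Math. \textbf{218} (2008), 1526--1565.

\bibitem{Sc} A. Schmitt, \emph{Moduli for decorated tuples of sheaves and representation spaces for quivers}, Proc. Indian Acad. Sci. Math. Sci. \textbf{115} (2005), 15--49.

\bibitem{Si} C. T. Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. \textbf{1} (1988), 867--918.

\bibitem{Y1} Y. Yang, \emph{Prescribing topological defects for the coupled Einstein and Abelian Higgs equations}, Comm. Math. Phys. \textbf{170} (1995), 541--582.

\bibitem{Y2} Y. Yang, \emph{Static cosmic strings on $S^2$ and criticality}, Proc. Roy. Soc. London A \textbf{453} (1997), 581--591.

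\bibitem{Zh} K. Zhang, \emph{A quantization proof of the uniform Yau--Tian--Donaldson conjecture}, arXiv:2102.02438.

\end{thebibliography}

\end{document}
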